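\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,geometry,enumitem}
\usepackage[colorlinks=false]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
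\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\setlist[enumerate]{itemsep=0.2pt,topsep=2pt}

\begin{document}

\title{Potential Automorphy and Jannsen's Conjecture for K3 Surfaces of Picard Rank 18}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first part of this paper proves a potential automorphy theorem for polarized Galois representations that are non-split iterated extensions. Their constituents need not be conjugate self-dual or have the same weight. In the second part we use it to prove Jannsen's vanishing conjecture for the tensor product of two regular motives over a CM field, at large ordinary primes satisfying residual hypotheses and for twists beyond an explicit bound. The factors need not be self-dual or automorphic, and the product need not be regular. In particular we determine the dimensions of the Bloch--Kato Selmer groups of K3 surfaces of Picard rank $18$ in these twists.
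\end{abstract}

\tableofcontents
\newpage

\section{Backgrounds}
\subsection{Introduction and Notations}

Let $K$ be a totally real or CM field and let $X/K$ be a K3 surface. Write $T$ for its transcendental lattice and $T_p$ for the corresponding summand of $H^2(X_{\overline K},\Q_p)$. Potential automorphy of $T$, which Gu \cite{Gu} studies in geometric Picard rank at least $17$, gives the meromorphic continuation of $L(T,s)$. The next question is what the zeros of this function at the integers mean.

For $n\ge 4$ the expected functional equation determines the order of vanishing at $s=3-n$. Bloch and Kato \cite{BK90} predict that this order is the dimension of $H^1_f(K,T_p(n))$. By the Euler characteristic formula, their prediction is the case $i=2$ of Jannsen's conjecture \cite{Jan}:
\[H^2\big(G_{K,S},H^i(X_{\overline K},\Q_p(n))\big)=0\qquad\text{for }n\ge i+2.\]
Here $S$ is a finite set containing the places above $p$ and the places of bad reduction. For $i=0$ this is Soul\'e's theorem \cite{Sou}, which rests on Borel's computation of the $K$-groups of number fields. No such computation is available for a K3 surface. Our main theorem obtains the vanishing from potential automorphy instead.

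\begin{thm}\label{main}
Suppose that $X$ has geometric Picard rank $18$, that the Hodge structure $T\otimes\Q$ has endomorphism algebra $\Q$, and that the extension of $K$ cut out by $\det(T_p(1))$ is totally real or CM. Let $p$ be a sufficiently large prime such that the discriminant of $T$ is a square modulo $p$ and $X$ has good ordinary reduction at all places above $p$. Then
\[H^2\big(G_{K,S},H^2(X_{\overline K},\Q_p(n))\big)=0\]
for every $n\ge 7$ with $n\not\equiv1,2,3\pmod{p-1}$.
\end{thm}

These primes have positive lower density by \cite{BZ}, and each $n\ge7$ is covered by all but finitely many of them. The Bloch--Kato dimension formula and the weak Leopoldt conjecture follow for the same twists (Corollary \ref{BKcor}).

\begin{eg}
Let $E_1,E_2$ be elliptic curves over $K$ without complex multiplication and not isogenous over $\overline K$. The Kummer surface of $E_1\times E_2$ satisfies the hypotheses, and $T_p=H^1(E_1)\otimes H^1(E_2)$. The theorem applies to every large $p$ above which both curves are ordinary.
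\end{eg}

The Hodge numbers of $T$ are $(1,2,1)$, so $T$ is not regular. What we use is that $T_p$ is potentially a tensor product of two regular representations. The general result is the following. In this paper ``ordinary'' includes having distinct Hodge--Tate weights (Definition \ref{ord}).

\begin{thm}\label{tensor}
Let $a,b\ge0$, and let $d$ be the least odd integer greater than $\max(a,1)$. There is a constant $p_0(a,b)$ with the following property. Let $K$ be a CM field and $p>p_0(a,b)$ a prime with $[K(\zeta_p):K]=p-1$. Let $S$ be a finite set of places, stable under complex conjugation and containing those above $2p$. Let $A$ and $B$ be ordinary $\Z_p$-representations of $G_{K,S}$, pure of weights $a$ and $b$, with Hodge--Tate weights in $[0,a]$ and $[0,b]$. Let
\[n\ge a+b+d+2,\qquad B'=B^\vee(1-n),\qquad V=\Hom(A,B')\otimes\Q_p .\]
Assume that:
\begin{enumerate}
\item[(1)] $\bar A$ and $\bar B$ are absolutely irreducible.
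\item[(2)] $\Hom_{G_w}(\bar A,\bar B')=0$ for every $w\mid p$.
\item[(3)] There are a prime $\q\notin S$ and ordinary characters $\chi_A,\chi_B:G_{K,S}\to\overline\Q_p^\times$ whose values $\alpha,\beta$ at $\Frob_\q$ lie in $\Z_p$ and are eigenvalues of $\Frob_\q$ on $A$ and $B'$ respectively. Moreover $\bar\alpha^2$ is not an eigenvalue of $\Frob_\q^2$ on $\bar B'$, and $\bar\beta^2$ is not one on $\bar A$.
\end{enumerate}
Then $H^1(G_{K,S},V)\to\bigoplus_{w\mid p}H^1(G_w,V)$ is injective.
\end{thm}

The Hodge--Tate weights of $V$ are positive, so this gives $H^1_f(K,V)=0$. By Poitou--Tate duality it also gives
\[H^2\big(G_{K,S},A\otimes B\otimes\Q_p(n)\big)=0,\]
provided that $H^0(G_v,V)=0$ for the places $v\in S$ not above $p$. This proviso holds when $A\otimes B$ is a summand of $H^{a+b}$ of a smooth projective variety, because Frobenius eigenvalues on cohomology are algebraic integers \cite{Och}. Chapter 7 shows how hypothesis (3) is checked in practice.

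We recall the closest earlier work. Euler systems give Jannsen's conjecture for all but finitely many, unspecified, twists of a modular form \cite{Kato} or of a Hecke character of an imaginary quadratic field (see \cite{Bars}). To treat a given twist in this way one needs the non-vanishing of a $p$-adic regulator. The Beilinson--Flach Euler system \cite{KLZ} has the same limitation, and its big image hypothesis fails for the tensor product of two elliptic curves. Automorphy lifting has been used to prove the vanishing of \emph{adjoint} Selmer groups \cite{NT,Tho22,AHTW}, which have weight zero. A class of positive weight is not a deformation of a pure representation, so we argue differently.

A non-zero class in the kernel in Theorem \ref{tensor} is an extension of $A$ by $B'$ in which the subrepresentation has the larger weight. We link several twists of it into one long polarized extension with distinct Hodge--Tate weights, and prove that its semisimplification is potentially automorphic on a definite unitary group. Its Frobenius eigenvalues then contradict the classification of unitary representations of $\GL_N$ over a local field.

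In Chapter 2 we show that residual Selmer groups can be made small compared with the degree by a soluble totally real extension. The pairing used there is a tame version of the height of Mazur and Tate \cite{MT}, and the idea of controlling Selmer groups through the choice of ramified primes goes back to Mazur and Rubin \cite{MR}.

In Chapter 3 we set up deformation rings and Hecke algebras, and in Chapter 4 we compare them at a \emph{good} prime of characteristic $p$. We use Taylor's method for avoiding Ihara's lemma \cite{Tay}, together with the way in which Pan \cite{Pan} and Newton and Thorne \cite{NT} patch when residual Frobenius eigenvalues are repeated.

In Chapter 5 we prove the potential automorphy theorem. The connectedness argument is due to Skinner and Wiles \cite{SW}. It was extended to higher rank in \cite{Tho15,ANT}, and we take from \cite{ANT} the observation that the reducible locus needs to be bounded only inside the automorphic locus. Those two papers require a Steinberg place and conjugate self-dual residual constituents, and we have neither. Residual automorphy comes from the Dwork family \cite{HSBT}. In Chapter 6 we build the long extension and prove Theorem \ref{tensor}, and in Chapter 7 we apply it to K3 surfaces.

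Our arguments do not give the whole conjecture. Jannsen's range in Theorem \ref{tensor} is $n\ge a+b+2$, so we miss $d$ twists. For K3 surfaces these are $n=4,5,6$. We say nothing about non-ordinary primes or about Picard rank at most $17$.

We write $G_v$ and $I_v$ for decomposition and inertia groups, $c_v$ for a complex conjugation, $\Frob_v$ for geometric Frobenius, and $\Ver$ for the transfer. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. CM fields are imaginary, and a bar denotes reduction. Except in Chapter 4, $\OO$ is the ring of integers of a \emph{totally ramified} finite extension of $\Q_p$ containing $\zeta_p$, with uniformizer $\varpi$.

Let $F$ be totally real. A \emph{base change} replaces $F$ by a finite totally real extension $F'$, and a CM extension $K$ of $F$ by $KF'$. We always take $F'$ linearly disjoint over $F$ from the Galois closure of the field generated by $K$, $\zeta_p$ and the finite Galois modules under discussion, so that residual images do not change. There are soluble base changes with any prescribed Galois completions at finitely many finite places \cite[Lemma 4.1.2]{CHT}.

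\subsection{Admissible Polarized Representations}

\begin{defn}\label{ord}
For $v\mid p$, a character of $G_v$ is \emph{ordinary of weight} $h\in\Z$ if it agrees with $\epsilon^{-h}$ on an open subgroup of $I_v$. A Galois representation on a finite free module is \emph{ordinary} if at every $v\mid p$ it has a $G_v$-stable full flag of direct summands whose graded pieces are ordinary characters of strictly increasing weights. This flag is unique.
\end{defn}

An ordinary global character comes from an algebraic Hecke character, and so it is pure.

\begin{defn}
Let $F$ be totally real. A \emph{marked module} is a finite $\F_p[G_{F,S}]$-module $M$ with a $G_v$-stable subspace $M_v^+$ for each $v\mid p$. Submodules and quotients receive the induced markings. Put
\[\chi(M)=\frac1{[F:\Q]}\Big(\sum_{v\mid p}[F_v:\Q_p]\dim M_v^+-\sum_{v\mid\infty}\dim M^{c_v}\Big).\]
We call $M$ \emph{nonpositive} if $\chi(M')\le0$ for every submodule $M'$.
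\end{defn}

Nonpositivity is preserved by base change, by extensions, and by twisting by a totally even quadratic character that is trivial at the places above $p$.

\begin{lem}\label{mirror}
Let $K/F$ be a CM extension split above $p$. Suppose that $M=H_+\oplus H_-$ as a $G_K$-module, that the elements outside $G_K$ exchange the summands, and that each $M_v^+$ is $H_+$ or $H_-$. Then $M$ is nonpositive.
\end{lem}
\begin{proof}
For a submodule $M'$, the two spaces $M'\cap H_\pm$ have the same dimension, and $1+c_v$ embeds either of them in $M'^{c_v}$.
\end{proof}

Let $K/F$ be a CM extension split above $p$, and let $\GG_n$ be the group of \cite[\S2.1]{CHT}. A \emph{polarized representation} is a continuous homomorphism $r:G_{F,S}\to\GG_n(\OO)$ such that the preimage of the identity component is the group of $K$ and the multiplier $\mu$ is totally odd. Given a complex conjugation $c$, it amounts to a representation $\rho$ of $G_K$ with a perfect symmetric pairing satisfying
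\[\langle\rho(g)x,\rho(cgc)y\rangle=\mu(g)\langle x,y\rangle.\]
On $\ad r=\End(\rho)$, the element $c$ acts as minus the adjoint for this pairing.

\begin{defn}\label{adm}
A polarized representation $r$ is \emph{admissible} if $\rho$ is ordinary, $\mu$ is a power of $\epsilon$ times a character of finite order, and the following hold.
\begin{enumerate}
\item[(a)] The constituents of $\bar\rho$ are absolutely irreducible and pairwise non-isomorphic, and $\bar\rho$ has a unique composition series.
\item[(b)] $[K(\zeta_p):K]=p-1$, and $\bar\rho^{ss}\not\cong\bar\rho^{ss}\otimes\theta$ for every non-trivial character $\theta$ of $\Gal(K(\zeta_p)/K)$.
\item[(c)] Let $\fu\subset\ad\bar r$ be the nilradical of the stabilizer of the composition series. Mark it by $\fu\cap\fb_v$, where $\fb_v$ is the stabilizer of the reduction of the ordinary flag at $v$. Then $\fu$ is nonpositive.
\end{enumerate}
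\end{defn}

A composition series is unique exactly when all its subquotients of length two are non-split.

\section{Selmer Groups in $p$-extensions}

In this chapter $F$ is totally real, $p$ is odd and $S$ contains the places above $p$. For an extension $F'/F$, let $S(F')$ be the set of places above $S$. For a marked module $M$, put
\[\Sel(F',M)=\ker\Big(H^1(G_{F',S},M)\to\bigoplus_{v\mid p}H^1(G_v,M/M_v^+)\Big).\]
Our goal is the following statement.

\begin{thm}\label{small}
Let $M_1,\dots,M_k$ be nonpositive modules of dimension less than $p/2$, let $Q$ be a finite set of primes outside $S$, and let $\delta>0$. There is a soluble base change $F'/F$, split at $Q$, such that
\[|S(F')|\le\delta[F':\Q],\qquad \dim\Sel(F',M_i)\le\delta[F':\Q]\quad(1\le i\le k).\]
Moreover, we can make all the local degrees at $S(F')$ arbitrarily large while $|S(F')|$ stays fixed.
\end{thm}

\subsection{Extensions Ramified at One Prime}

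\begin{lem}\label{oneprime}
Let $S'\supset S\cup Q$ be a finite set generating the class group, and choose $a_v\in\Z/p^j$ for $v\in S'$. There is an element
\[\sigma\in\Gal\big(F(\mu_{p^j},(\OO_{F,S'}^\times)^{1/p^j})/F(\mu_{p^j})\big),\]
trivial if all the $a_v$ vanish, with the following property. For every prime $q\notin S'$ with Frobenius $\sigma$ there is a surjection $\psi:G_F\to\Z/p^j$ which is totally ramified at $q$, is unramified elsewhere, and has $\psi(\Frob_v)=a_v$ for $v\in S'$.
\end{lem}
\begin{proof}
As $p$ is odd, Kummer theory identifies the Galois group with $\Hom(\OO_{F,S'}^\times,\Z/p^j)$. Let $\sigma$ correspond to $u\mapsto-\sum a_v\operatorname{ord}_v(u)$. For a suitable surjection $\log_q:\OO_{F_q}^\times\to\Z/p^j$, the character $\log_q+\sum a_v\operatorname{ord}_v$ of the $S'$-id\`eles kills the $S'$-units. It therefore defines a character of the id\`ele class group.
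\end{proof}

Write $F_\psi$ for the field cut out by $\psi$. Since it is totally ramified at $q$, it is a base change for all but finitely many $q$.

\begin{lem}\label{nogrow}
We have $\dim\Sel(F_\psi,M)\le p^j\big(\dim\Sel(F,M)+(|S|+1)\dim M\big)$.
\end{lem}
\begin{proof}
Let $G_F$ act on $\F_p[t]/t^i$ through $(1+t)^\psi$, for $i\le p^j$. Let $H_i$ be the Selmer group of $M\otimes\F_p[t]/t^i$ with ramification allowed at $q$, and let $h_i$ be its dimension. By Shapiro's lemma $\Sel(F_\psi,M)\subset H_{p^j}$. We have $h_1\le\dim\Sel(F,M)+\dim M$. The long exact sequences give $h_{i+1}\le h_i+h_1+|S|\dim M$, where the last term accounts for the local connecting maps out of $H^0(G_v,M/M_v^+)$.
\end{proof}

Put $\mathcal X=\Sel(F,M)$, let $\mathcal Y\subset H^1(G_{F,S},M^\vee(1))$ be the dual Selmer group, and let $L=F(M,\mu_p)$. For $\sigma,\tau\in G_L$ define a bilinear form on $\mathcal X\times\mathcal Y$ by
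\[B_{\sigma,\tau}(x,y)=\langle x(\sigma),y(\tau)\rangle-\langle x(\tau),y(\sigma)\rangle .\]
It has rank at most $2\dim M$. Let $\mathcal B$ be the span of these forms.

\begin{lem}\label{drop}
If $\mathcal B$ contains a form of rank $\varrho$, there is a base change $F_\psi$ of degree $p$, split at $S\cup Q$, such that $\dim\Sel(F_\psi,M)\le p(\dim\mathcal X+\dim M)-\varrho$.
\end{lem}
\begin{proof}
Choose cocycles representing $\mathcal X$ and $\mathcal Y$ linearly. The class $x\cup y\in H^2(G_F,\mu_p)$ is locally trivial, hence trivial. Choose cochains $c_{x,y}$, bilinear in $(x,y)$, with $dc_{x,y}=x\cup y$. Take $S'$ so large that they are defined on $G_{F,S'}$. On $G_L$ we have
\[c_{x,y}(\sigma\tau)=c_{x,y}(\sigma)+c_{x,y}(\tau)-\langle x(\sigma),y(\tau)\rangle .\]
So $c_{x,y}$ is additive on the commutator subgroup of $G_L$, and $c_{x,y}([\sigma,\tau])=-B_{\sigma,\tau}(x,y)$. The given form is therefore $(x,y)\mapsto c_{x,y}(\gamma)$ for a product of commutators $\gamma$.

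Choose $q$ with Frobenius $\gamma$ in a finite quotient through which all these cochains and the Kummer extension of Lemma \ref{oneprime} factor. As $\gamma$ is trivial on the Kummer extension, we obtain $\psi$ of order $p$ that is trivial on $G_v$ for all $v\in S'$.

Suppose that $x\in\mathcal X$ lifts to a cocycle $x+tx'$ in $H_2$. Then $dx'=-\psi\cup x$, so
\[z=x'\cup y-\psi\cup c_{x,y}\]
is a $2$-cocycle with values in $\mu_p$. Its local invariant vanishes outside $S'\cup\{q\}$, where it is unramified. The invariant also vanishes on $S'$, where $z=x'\cup y$ and the two classes satisfy orthogonal local conditions. On $G_q$ the cocycles $x,y$ vanish and $c_{x,y}$ is an unramified character, so the invariant at $q$ is a non-zero multiple of $c_{x,y}(\gamma)$. By reciprocity, $c_{x,y}(\gamma)=0$ for all $y$.

Thus the image of $H_2\to H_1$ has dimension at most $\dim\mathcal X+\dim M-\varrho$. Since $\psi$ is trivial at the places above $p$, the local connecting maps vanish and $h_{i+1}\le h_i+h_1$. The bound on $h_p$ follows.
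\end{proof}

\subsection{Proof of Theorem \ref{small}}

Implied constants depend only on $p$ and the $M_i$. It suffices to prove the bounds with $O(\delta)$ in place of $\delta$. Let $\mathcal M$ be the finite set of all submodules of the $M_i$, and put $s(F',M)=\dim\Sel(F',M)/[F':\Q]$.

Consider the base changes $F'$ that are towers of extensions as in Lemma \ref{oneprime}, are split at $Q$, and satisfy $|S(F')|\le\delta[F':\Q]$. They exist: take $a_v=1$ on $S$, $a_v=0$ on $Q$, and $j$ large. Choose one for which $\sum_{M\in\mathcal M}s(F',M)$ is within $\delta$ of its infimum. By Lemma \ref{nogrow}, a further step raises each term by at most $O(\delta)$. By Lemma \ref{drop}, for each $M\in\mathcal M$, every form in the space $\mathcal B$ over $F'$ must then have rank $O(\delta)[F':\Q]$.

We show that $s(F',M)=O(\delta)$ by induction on $\dim M$. Let $B\in\mathcal B$ have maximal rank $\varrho$, and let $\mathcal X_0,\mathcal Y_0$ be its two kernels. Every $B_{\sigma,\tau}$ vanishes on $\mathcal X_0\times\mathcal Y_0$. Indeed, otherwise some minor of size $\varrho+1$ of $B+\lambda B_{\sigma,\tau}$ would be a non-zero polynomial in $\lambda$ of degree at most $2\dim M<p$, and it would be non-zero at some $\lambda\in\F_p$.

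Let $M'$ be the submodule spanned by $x(G_L)$ for $x\in\mathcal X_0$. The image of $\mathcal X_0$ in $H^1(G_{F',S},M/M')$ is inflated from $\Gal(L/F')$, so it has bounded dimension. Comparing local conditions gives
\[\dim\mathcal X_0\le\dim\Sel(F',M')+O(|S(F')|).\]
If $M'\ne M$ we are done by induction.

If $M'=M$, choose at most $\dim M$ classes $x_i\in\mathcal X_0$ whose values on $G_L$ span $M$. Let $H\subset G_L$ be their common kernel. For $\tau\in H$ and $y\in\mathcal Y_0$, the vanishing of all the $B_{\sigma,\tau}(x_i,y)$ gives $y(\tau)=0$. So $\mathcal Y_0$ is inflated from a group of bounded order, and $\dim\mathcal Y\le\varrho+O(1)$. The Greenberg--Wiles formula reads
\[\dim\mathcal X=\dim\mathcal Y+\chi(M)[F':\Q]+O(|S(F')|).\]
Since $\chi(M)\le0$, this completes the induction.

For the last assertion, make one more step with $a_v=1$ on $S(F')$ and $j$ large, and use Lemma \ref{nogrow}. \qed

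\section{Deformation Rings and Hecke Algebras}\label{setup}

In this chapter and the next we make the following assumptions.
\begin{itemize}
\item $N$ is even and $p>2N^2$. The CM extension $K/F$ is unramified at all finite places, and $[F:\Q]$ is even.
\item $S=S_p\sqcup S_0$ is a finite set of places of $F$ that split in $K$, where $S_p$ is the set of places above $p$. We fix a place of $K$ above each, and put $d_v=[F_v:\Q_p]$ for $v\in S_p$.
\item $\bar r$ is the reduction of an admissible representation of $G_{F,S}$ of rank $N$ with multiplier $\epsilon^{1-N}$. In particular it comes with a flag at each $v\in S_p$.
\item $\bar\rho$ and $\bar\epsilon$ are trivial on $G_v$ for $v\in S$.
\end{itemize}
The constants implied by $O(|S|)$ depend only on $N$.

\subsection{Deformations and Pseudodeformations}

Let $R$ be the complete local $\OO$-algebra that classifies the following data.
\begin{enumerate}
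\item[(i)] A lift of $\bar r$ on $G_{F,S}$ with multiplier $\epsilon^{1-N}$, such that inertia at $S_0$ has characteristic polynomial $(X-1)^N$.
\item[(ii)] For each $v\in S_p$, a $G_v$-stable flag lifting the given one, whose graded characters $\chi_{v,1},\dots,\chi_{v,N}$ kill $\Art(\mu_{p^\infty}(F_v))$.
\end{enumerate}
Let $U_v$ be the pro-$p$ part of $\OO_{F_v}^\times$, and let $\Lambda=\OO[[\prod_{v\in S_p}(U_v/\mathrm{torsion})^N]]$. This is a power series ring in $N[F:\Q]$ variables. The characters $\chi_{v,i}\epsilon^{i-1}$ make $R$ a $\Lambda$-algebra.

\begin{lem}\label{conn}
If the irreducible components of $\Spec R$ are divided into two non-empty sets, the two unions meet in dimension at least $N[F:\Q]-O(|S|)$.
\end{lem}
\begin{proof}
The ring of all lifts has a presentation over $\OO$ with $\dim Z^1(G_{F,S},\ad\bar r)$ generators and $\dim H^2(G_{F,S},\ad\bar r)$ relations. By the Euler characteristic formula the difference is $N^2+[F:\Q]N(N+1)/2$. The maximal pro-$p$ quotient of $G_v$ has $d_v+2$ generators, so stability of a flag costs $(d_v+2)N(N-1)/2$ equations. The remaining conditions cost $N|S|$ equations. Hence $R$ has a presentation with at least $N[F:\Q]-O(|S|)$ more generators than relations. Now apply Grothendieck's connectedness theorem \cite[Theorem 2.4]{BR}.
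\end{proof}

For a finite set of primes $Q$, let $\Gamma_Q$ be the quotient of $G_{F,S\cup Q}$ in which the kernel of $(\bar r,\bar\epsilon)$ is replaced by its maximal pro-$p$ quotient. Lifts of $\bar r$ and of its pseudocharacter factor through this group \cite[Lemma 3.8]{Che}.

More generally, let $\Gamma$ be a topologically finitely generated profinite group with a surjection onto $\Gamma_\emptyset$, a lift of the involution $c$, and lifts of the maps $G_v\to\Gamma_\emptyset$ for $v\in S$. Let $\Gamma^0$ be the subgroup of index two defined by $K$. Let $P(\Gamma)$ be the complete Noetherian local ring that classifies continuous pseudocharacters $t$ of $\Gamma^0$ lifting $\tr\bar\rho$, together with residually trivial characters $\chi_{v,i}$ of $G_v$ killing $\Art(\mu_{p^\infty}(F_v))$, subject to
\[t(cgc)=\epsilon^{1-N}(g)t(g^{-1}),\qquad t|_{G_v}=\sum_i\chi_{v,i},\qquad t\Big(g\prod_{i=1}^N\big(g_i-\chi_{v,i}(g_i)\big)\Big)=0\]
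for $g\in\Gamma^0$, $v\in S_p$ and $g_i\in G_v$.

The universal Cayley--Hamilton quotient of $P(\Gamma)[[\Gamma^0]]$ is finite over $P(\Gamma)$ \cite[Proposition 3.6]{WE}. It carries the anti-involution $g\mapsto\epsilon^{1-N}(g)cg^{-1}c$. Let $\mathfrak X(\Gamma)$ be the finite type $P(\Gamma)$-scheme that classifies its matrix representations with trace $t$, together with a perfect symmetric pairing inducing the anti-involution. The completion of $\mathfrak X(\Gamma)$ at $\bar r$ classifies lifts of $\bar r$ to $\Gamma$ with characters $\chi_{v,i}$ as above.

\begin{lem}\label{smooth}
Let $x\in\mathfrak X(\Gamma)$ be a point at which $\rho$ is absolutely irreducible.
\begin{enumerate}
\item[(1)] The map $\mathfrak X(\Gamma)\to\Spec P(\Gamma)$ is smooth at $x$, of relative dimension $N^2$.
\item[(2)] Suppose that the values $\chi_{v,i}(g_0)$ are distinct at $x$ for some $g_0\in G_v$. Then near $x$ there is a unique $G_v$-stable flag with graded characters $\chi_{v,i}$.
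\end{enumerate}
\end{lem}
\begin{proof}
Near the image of $x$ the Cayley--Hamilton algebra is Azumaya \cite[Corollary 2.23]{Che}, and its involution is orthogonal. \'Etale locally it is $M_N$ with the transpose, and then $\mathfrak X(\Gamma)$ is $\GL_N/\{\pm1\}$. This proves (1).

Near $x$ the matrices $\rho(g)$ span $M_N$, so $\prod_i(\rho(g_i)-\chi_{v,i}(g_i))=0$. Let $\Fil_i$ be the sum of the first $i$ eigenlines of $g_0$; this is the only possible flag. Taking $g_j=g_0$ for $j\ne i$ shows that $\rho(g_i)-\chi_{v,i}(g_i)$ maps $\Fil_i$ into $\Fil_{i-1}$.
\end{proof}

\subsection{Ordinary Automorphic Forms}

Let $G/F$ be the unitary group of rank $N$ for $K/F$ that is compact at infinity and quasi-split at all finite places. Let $\zeta=(\zeta_{v,i})$ be a system of characters of order dividing $p$ of the residue fields at $v\in S_0$, with $1\le i\le N$. We need only $\zeta=1$ and one choice $\zeta_0$ for which the $N$ characters at each $v$ are distinct.

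Let $Q$ be a finite set of primes outside $S$ that split in $K$ and have norm $1$ modulo $p$. Let $\Delta_Q$ be the maximal $p$-power quotient of $\prod_{q\in Q}(k(q)^\times)^N$, with augmentation ideal $\fa$. We take Iwahori level with character $\zeta$ at $S_0$, the kernel of the map from the Iwahori subgroups to $\Delta_Q$ at $Q$, and hyperspecial level at the other places away from $p$.

Let $M_Q^\zeta$ be the Pontryagin dual of Hida's space of ordinary forms of this level, localized at the maximal ideal of $\bar\rho^{ss}$ and tensored with $\Lambda$. We use the following standard facts; see \cite[\S2]{Ger}, \cite[\S\S6, 8]{Tho12} and \cite[\S4]{Tho15}. They apply without an auxiliary level because $G(F)$ has no element of order $p$, as $[K(\zeta_p):K]>N$.
\begin{enumerate}
\item[(A1)] $M_Q^\zeta$ is finite free over $\Lambda[\Delta_Q]$, and $M_Q^\zeta/\fa$ is the module of Iwahori level at $Q$. There is a Hecke-equivariant isomorphism $M_Q^{\zeta_0}/\varpi\cong M_Q^1/\varpi$.
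\item[(A2)] The Hecke operators give an action of $P(\Gamma_Q)$ on $M^\zeta_Q$. For this action, inertia at $v\in S_0$ has the characteristic polynomial of $\bigoplus_i\zeta_{v,i}^{-1}$, and the roots of the characteristic polynomial of inertia at $q\in Q$ are the diamond operators.
\item[(A3)] Let $\TT$ be the image of $P(\Gamma_\emptyset)$ in $\End(M^1_\emptyset)$. An $\OO$-point of $\TT$ at which the $\chi_{v,i}$ are ordinary of strictly increasing weights comes from an automorphic representation of $G$. Conversely, an ordinary conjugate self-dual cuspidal representation of $\GL_N/K$ of weight zero gives a point of $\TT$ if it has residual representation $\bar\rho^{ss}$, is unramified outside $S$, and has Iwahori-fixed vectors at $S$.
\end{enumerate}
The \emph{automorphic locus} $Z\subset\Spec R$ is the preimage of $\Spec\TT\subset\Spec P(\Gamma_\emptyset)$.

\section{Patching at a Good Prime}

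\begin{defn}\label{good}
A prime $\p\subset R$ is \emph{good} if it contains $\varpi$, has $\dim R/\p=1$, and the representation $\rho_\p$ over its residue field has the following properties.
\begin{enumerate}
\item[(1)] It is absolutely irreducible.
\item[(2)] It is trivial on $G_v$ for $v\in S_0$.
\item[(3)] For each $v\in S_p$, the characters $\chi_{v,1},\dots,\chi_{v,N}$ are multiplicatively independent on $I_v\cap\ker\epsilon$.
\end{enumerate}
\end{defn}

\begin{thm}\label{RT}
If a good prime $\p$ lies in $Z$, then so does every irreducible component of $\Spec R$ through $\p$.
\end{thm}

For the proof we may enlarge $\OO$, now allowing its residue field $k$ to grow. We can then assume that the normalization of $R/\p$ is $k[[u]]$. Put $\KK=k((u))$, let $W=\ad r_\p$ over $k[[u]]$, and put $W_\KK=W\otimes\KK$. We identify $W$ with its dual by the trace form.

\subsection{Taylor--Wiles Primes}

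\begin{lem}\label{TW}
Let $H=G_{K(\zeta_{p^\infty})}$. Then $\rho_\p|_H$ is absolutely irreducible. For every non-zero $y\in H^1(G_{F,S},W_\KK(1))$ there is $\sigma\in H$ such that $\rho_\p(\sigma)$ has distinct eigenvalues and $y(\sigma)\notin(\sigma-1)W_\KK$.
\end{lem}
\begin{proof}
By Definition \ref{good}(3), the Zariski closure of $\rho_\p(H)$ contains a maximal torus of $\GL_N$. So $\rho_\p|_H$ is multiplicity free. If it were reducible, $\rho_\p$ would be induced from a subfield of $K(\zeta_{p^\infty})$ of degree at most $N<p$ over $K$. Such a field lies in $K(\zeta_p)$, which contradicts Definition \ref{adm}(b).

Each component of the Zariski closure contains a coset of the torus in its normalizer. A generic element of such a coset has distinct eigenvalues, because $p>N$. Hence the $\sigma$ with distinct eigenvalues are dense in $H$.

Suppose that $y(\sigma)\in(\sigma-1)W_\KK$ for all these $\sigma$. Then $\tr(y(\sigma)\rho_\p(\sigma))=0$ for them, and so on all of $H$. The first order deformation of $\rho_\p|_H$ defined by $y$ has constant trace, so it is trivial. Thus $y$ is inflated from $H^1(\Gal(K(\zeta_{p^\infty})/F),W_\KK(1)^H)$. This group vanishes, since an abelian group is acting on a line through a non-trivial character.
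\end{proof}

We define local conditions $L_v\subset H^1(G_v,W_\KK)$. For $v\in S_0$ put $L_v=0$. For $v\in S_p$ let $\fb$ be the stabilizer of the flag. Let $L_v$ be the image of the classes in $H^1(G_v,\fb)$ whose diagonal part kills $\Art(\mu_{p^\infty}(F_v))$.

The $\chi_{v,i}$ are distinct and $\bar\epsilon|_{G_v}=1$. So $H^0(G_v,W_\KK/\fb)=0$, the nilradical of $\fb$ has no $H^2$, and $H^2(G_v,\fb)$ has dimension $N$. The condition on the diagonal has codimension $N$. Hence
\[\dim L_v-\dim H^0(G_v,W_\KK)=d_vN(N+1)/2.\]
Neither $W_\KK$ nor $W_\KK(1)$ has $G_F$-invariants. The Greenberg--Wiles formula, in the limit over $k[u]/u^m$, therefore gives
\begin{equation}\label{GW}
\dim H^1_L-\dim H^1_{L^\perp}=N[F:\Q]-N^2|S_0|
\end{equation}
for the Selmer and dual Selmer groups on $G_{F,S}$.

By Lemma \ref{TW} there are $\sigma_1,\dots,\sigma_e\in H$, each with distinct eigenvalues, such that
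\begin{equation}\label{inj}
H^1_{L^\perp}\longrightarrow\bigoplus_{i=1}^eW_\KK/(\sigma_i-1)W_\KK
\end{equation}
is injective. Choose sets of primes $Q_j=\{q_{1,j},\dots,q_{e,j}\}$, split in $K(\zeta_{p^j})$, whose Frobenius elements tend to the $\sigma_i$ in $\Gamma_\emptyset$ as $j\to\infty$.

\subsection{The Patched Deformation Ring}

Fix a non-principal ultrafilter $\UU$ on the positive integers. ``Most $j$'' means all $j$ in a set belonging to $\UU$.

Let $\Phi$ be the free profinite product of $\langle c\rangle=\Z/2$ with a free group. The free group has one letter for each member of fixed finite generating sets of $\Gamma_\emptyset$ and of the $G_v$, $v\in S$, and further letters $\varphi_i,\tau_i$ for $1\le i\le e$. Map $\Phi$ to $\Gamma_{Q_j}$ by lifting the generators of $\Gamma_\emptyset$, using the natural maps on $c$ and the $G_v$, and sending $\varphi_i,\tau_i$ to a Frobenius element and a generator of inertia at $q_{i,j}$. This map is surjective, as one checks modulo the Frattini subgroup of the pro-$p$ kernel of $(\bar r,\bar\epsilon)$.

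Let $N_j$ be its kernel. Let $N_\infty$ be the closed normal subgroup of limits along $\UU$ of sequences $n_j\in N_j$, and put $\Gamma_\infty=\Phi/N_\infty$. A continuous homomorphism from $\Phi$ to a finite group factors through $\Gamma_\infty$ if and only if it factors through $\Gamma_{Q_j}$ for most $j$. In the limit we obtain maps $G_v\to\Gamma_\infty\to\Gamma_\emptyset$, with $\varphi_i\mapsto\sigma_i$ and $\tau_i\mapsto1$. The elements $\varphi_i$ and $\tau_i$ commute in $\Gamma_\infty$.

Put $P_\infty=P(\Gamma_\infty)[[u]]$. Let $R_\infty$ be the power series ring in $u$ over the completed local ring of $\mathfrak X(\Gamma_\infty)$ at $\bar r$. The point $\p$ gives surjections from both rings to $k[[u]]$. A hat will denote completed localization at the kernel of such a surjection. By Lemma \ref{smooth},
\begin{equation}\label{frame}
\widehat R_\infty\cong\widehat P_\infty[[y_1,\dots,y_{N^2}]].
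\end{equation}

\begin{lem}\label{tangent}
Consider the quotient of $\widehat R_\infty/\varpi$ on which $\rho$ is trivial on $G_v$ for all $v\in S_0$. Its tangent space has dimension at most
\[g=N^2+N[F:\Q]-N^2|S_0|+Ne.\]
\end{lem}
\begin{proof}
After multiplication by a power of $u$, a tangent vector is a cocycle $\xi:\Gamma_\infty\to W$ together with deformations of the $\chi_{v,i}$. By Lemma \ref{smooth}(2), these deformations are determined by $\xi$, and $\xi$ satisfies the conditions $L_v$. The coboundaries have dimension $N^2$.

Since $\tau_i$ commutes with $\varphi_i$, the value $\xi(\tau_i)$ lies in the $N$-dimensional space $W_\KK^{\sigma_i}$. Modulo $u^m$, the cocycle $\xi$ factors through $\Gamma_{Q_j}$ for most $j$. If all the $\xi(\tau_i)$ vanish, it follows that $\xi$ factors through $\Gamma_\emptyset$, so its class lies in $H^1_L$.

In general, let $y$ be an integral cocycle in $H^1_{L^\perp}$. Apply global reciprocity to $\xi\cup y$ modulo $u^m$ and pass to the limit. The terms at $S$ vanish, and we obtain
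\[\sum_i b_i\tr\big(\xi(\tau_i)y(\sigma_i)\big)=0,\]
with $b_i\in\F_p^\times$ independent of $\xi$ and $y$. By \eqref{inj}, the tuples $(\xi(\tau_i))_i$ span a space of dimension at most $Ne-\dim H^1_{L^\perp}$. Now use \eqref{GW}.
\end{proof}

\subsection{The Patched Module}

The residual eigenvalues of the $\sigma_i$ need not be distinct, so the ranks of the modules $M_{Q_j}^\zeta$ need not be bounded. As in \cite{Pan,NT}, we recover finiteness after inverting a discriminant.

\begin{lem}\label{module}
There are finite $\widehat P_\infty$-modules $\widehat M^\zeta$, for $\zeta\in\{1,\zeta_0\}$, with the following properties.
\begin{enumerate}
\item[(1)] They are non-zero and Cohen--Macaulay of dimension $1+N[F:\Q]+Ne$.
\item[(2)] They are isomorphic modulo $\varpi$, and $\widehat M^\zeta$ satisfies the relations at $S_0$ in (A2).
\item[(3)] If all the $\tau_i$ are unipotent at a prime in the support of $\widehat M^1$, then the contraction of this prime to $P_\infty$ lies in $\Spec\TT[[u]]$.
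\end{enumerate}
\end{lem}
\begin{proof}
Write $M_j=M_{Q_j}^\zeta[[u]]$ and $M=M_\emptyset^\zeta[[u]]$. Put $S_\infty=\Lambda[[u]][[\Z_p^{Ne}]]$, with augmentation ideal $\fa$. It acts on $M_j$ through $\Delta_{Q_j}$.

Let $\PP$ be the power series ring in $u$ over the ring classifying pseudocharacters of $\Phi^0$ lifting $\tr\bar\rho$ together with characters $\chi_{v,i}$, with no relations between them. It surjects onto $P_\infty$ and acts on $M_j$ for large $j$. Let $\PP'$ be the quotient of $\PP[[\Z_p^{Ne}]]$ in which the $N$ generators of index $i$ are the roots of the characteristic polynomial of $\tau_i$. This is an $S_\infty$-algebra, it is finite over $\PP$, and it acts on $M_j$ by (A2). It has a unique prime $\p'$ above the kernel of $\PP\to k[[u]]$, and $\fa\subset\p'$. Define the $\PP'$-module
\[M_\infty=\varprojlim_I\prod_{\UU}M_j/IM_j,\]
where $I$ runs over the open ideals of $S_\infty$. By (A1) it is a completed free $S_\infty$-module, possibly of infinite rank.

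We next compare $M_j/\fa$ with $M$. Modulo $p^j$, the Iwahori--Hecke algebra at $q_{i,j}$ is $C\rtimes S_N$, where $C$ is the ring of Laurent polynomials in $N$ variables. The spherical idempotent is $e_0=\frac1{N!}\sum_{w\in S_N}w$. The centre $C^{S_N}$ acts through the coefficients of the characteristic polynomial of $\varphi_i$. After we invert the discriminant, $C$ is Galois over $C^{S_N}$. Then $C\rtimes S_N$ is the endomorphism ring of $C$ over $C^{S_N}$, and $e_0$ generates it as a two-sided ideal. Hence a power of the discriminant, with exponent independent of $j$, lies in $Ce_0C$ (compare \cite[\S3]{NT}).

Let $f\in\PP$ be the product of these powers for $\varphi_1,\dots,\varphi_e$. Then $f\notin\p'$. Since $C$ is generated by $N!$ elements over $C^{S_N}$, there is a $\PP$-linear map
\[(M/p^j)^{\oplus N!^e}\longrightarrow M_j/(\fa,p^j)\]
whose cokernel is killed by $f$. Also $M$ is a direct summand of $M_j/\fa$. In the limit, $M$ is a summand of $M_\infty/\fa$, and $(M_\infty/\fa)[1/f]$ is a quotient of $M[1/f]^{\oplus N!^e}$.

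It follows that each $(M_\infty/\fa^m)_{\p'}$ is finite over $\PP'_{\p'}$. So the $\p'$-adic completion $\widehat M^\zeta$ of $(M_\infty)_{\p'}$ is finite over $\widehat\PP'$, and hence over $\widehat\PP$. Each $\widehat M^\zeta/\fa^m$ is flat over $\widehat S_\infty/\fa^m$. By the local criterion, $\widehat M^\zeta$ is flat over the regular local ring $\widehat S_\infty$, which has dimension $1+N[F:\Q]+Ne$. Its closed fibre has finite length, because $M$ is finite over $\Lambda[[u]]$. Thus $\widehat M^\zeta$ is Cohen--Macaulay of the stated dimension if it is non-zero.

Property (2) is inherited from finite level. The module $\widehat M^1$ is non-zero because $\p\in Z$, and then $\widehat M^{\zeta_0}$ is non-zero too. This proves (1). A prime of $\widehat\PP'$ at which the $\tau_i$ are unipotent contains $\fa$, so (3) follows from the description of $(M_\infty/\fa)[1/f]$.

It remains to see that $\PP$ acts through $P_\infty$. Each relation $h$ defining $P_\infty$ is a limit along $\UU$ of elements $h_j\in\PP$ that kill $M_j$. Fix $m$ and an open ideal $I\supset\fa^m$. Filtering by the powers of $\fa$ shows that the cardinality of $f^m(M_j/I)$ is bounded independently of $j$. So this module is killed by a fixed power of $\m_\PP$, and hence by $h$ for most $j$. Therefore $hf^m$ kills $M_\infty/\fa^m$ for every $m$, and $h$ kills $\widehat M^\zeta$.
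\end{proof}

\subsection{Proof of Theorem \ref{RT}}

Let $R_0^\zeta$ be the completed tensor product over $v\in S_0$ of the rings of lifts of the trivial representation of $G_v$ with the inertial characteristic polynomials in (A2). We have $R_0^1/\varpi=R_0^{\zeta_0}/\varpi$. By \cite[Proposition 3.1]{Tay} and \cite[Lemma 3.3]{BLGHT}, for $\OO$ large enough:
\begin{itemize}
\item both rings are equidimensional of dimension $1+N^2|S_0|$, with generic points of characteristic zero;
\item $\Spec R_0^{\zeta_0}$ is irreducible;
\item each minimal prime of $R_0^1/\varpi$ contains a unique minimal prime of $R_0^1$.
\end{itemize}

Complete the localization of $R_0^\zeta[[u]]$ at the kernel of its map to $k[[u]]$, and let $\mathcal R^\zeta$ be the power series ring in $g$ variables over the result. It has dimension $1+N^2+N[F:\Q]+Ne$. The map $R_0^\zeta\to\mathcal R^\zeta$ is local and regular, and $k$ is algebraically closed in $\KK$. So the normalization of a component of $\Spec R_0^\zeta$ stays normal and local after base change to $\mathcal R^\zeta$. Hence components correspond bijectively, and the three properties pass to $\mathcal R^\zeta$, with its own dimension in the first.

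Let $\widehat R_\infty^\zeta$ be the quotient of $\widehat R_\infty$ defined by the relations at $S_0$. Lemma \ref{tangent} gives surjections $\mathcal R^\zeta\to\widehat R_\infty^\zeta$ that agree modulo $\varpi$. By \eqref{frame} and Lemma \ref{module}, the module $\mathcal N^\zeta=\widehat M^\zeta\otimes_{\widehat P_\infty}\widehat R_\infty$ is a non-zero maximal Cohen--Macaulay $\mathcal R^\zeta$-module. Its support is a union of components.

Thus $\mathcal N^{\zeta_0}$ has full support, and so $\mathcal N^1/\varpi$ has full support over $\mathcal R^1/\varpi$. By the third property, $\mathcal N^1$ has full support over $\mathcal R^1$, and hence over $\widehat R^1_\infty$.

A minimal prime of $R$ contained in $\p$ gives a prime of $R_\infty$ at which the $\tau_i$ act trivially. It lifts to $\widehat R_\infty^1$ by faithful flatness. By Lemma \ref{module}(3) it lies in $Z$. \qed

\section{Potential Automorphy of Admissible Representations}

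\subsection{An Automorphy Lifting Theorem}

\begin{thm}\label{lift}
Let $N$ be even and $p>2N^2$, and let $r$ be admissible of rank $N$ with multiplier $\epsilon^{1-N}$. Suppose that $\bar r$ has a second ordinary lift $r_0$, with the same multiplier and the same residual flags. Suppose that $\rho_0$ is absolutely irreducible in characteristic zero and comes from a conjugate self-dual cuspidal representation of weight zero that is an unramified twist of Steinberg at every place above $p$. Then, after a soluble base change, $\rho^{ss}$ comes from an automorphic representation of the definite unitary group of rank $N$.
\end{thm}
\begin{proof}
After a soluble base change we are in the situation of Chapter \ref{setup}, and both $r$ and $r_0$ are points of $R$. Apply Theorem \ref{small} with $\delta=1/4$ to $\fu$ and to the trivial module $\F_p$ marked by itself. We may then assume that
\[\dim\Sel(F,\fu)\le\tfrac14[F:\Q],\qquad\dim H^1(G_{F,S},\F_p)\le\tfrac14[F:\Q],\]
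and that all the $d_v$ are as large as we like compared with $|S|$.

\emph{Step 1. The closed fibre of $Z\to\Spec\Lambda$ has dimension at most $\frac14[F:\Q]+O(|S|)$.} Since $\TT$ is finite over $\Lambda$, the pseudocharacter is constant on the reduced fibre. Over this fibre, consider the projective scheme of stable self-dual filtrations whose graded pieces have the traces of the constituents of $\bar\rho$, in their given order. By Definition \ref{adm}(a) it has a single closed point.

Every one-dimensional point of the fibre lifts to this scheme. Indeed, a composition series over the fraction field saturates and reduces to that of $\bar\rho$. The same is true of its orthogonal, and the two series coincide because the constituents are distinct. So it is enough to bound the tangent space at the closed point.

After conjugation, a tangent vector is a cocycle with values in the stabilizer of the composition series. It is a coboundary modulo $\fu$, since the constituents are absolutely irreducible and keep their traces. So its class comes from $H^1(G_{F,S},\fu)$. It comes from $\Sel(F,\fu)$, because $\fu/(\fu\cap\fb_v)\to\ad\bar r/\fb_v$ is an injection of trivial $G_v$-modules. Coboundaries and deformations of the flags contribute $O(|S|)$.

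\emph{Step 2. There is a closed subset $\Xi\subset\Spec\Lambda/\varpi$ of codimension at least $\frac34[F:\Q]$ that contains the image of every one-dimensional prime of $R/\varpi$ at which $\rho$ is not absolutely irreducible.} After extending the residue field of such a prime, let $W$ be a proper irreducible subrepresentation. If $W$ were non-degenerate, the reductions of the saturated lattices in $W$ and $W^\perp$ would both contain the socle of $\bar\rho$. But the socle occurs only once in $\bar\rho^{ss}$. So $W\subset W^\perp$.

Let $\theta=\det W$. On $G_v$, the character $\theta\circ\Ver$ of $G_{F,S}$ is $\det W/\det(\rho/W^\perp)$. This equals $\prod_i\chi_{v,i}^{e_{v,i}}$ with $e_{v,i}\in\{0,\pm1\}$. The exponents are not all zero, since $W$ and $\rho/W^\perp$ account for disjoint sets of graded pieces of the flag.

Let $U^0$ be the kernel of the map from $\prod_{v\in S_p}U_v$ to the maximal abelian pro-$p$ quotient of $G_{F,S}$. It has rank at least $\frac34[F:\Q]$. For $(x_v)\in U^0$ we have $\prod_{v,i}\chi_{v,i}(\Art x_v)^{e_{v,i}}=1$. Let $\Xi$ be the union of the loci defined by these equations, over the finitely many choices of exponents.

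\emph{Step 3. Every closed subset of $Z$ of dimension at least $N[F:\Q]-O(|S|)$ contains a good prime.} Impose $\varpi=0$ and triviality at $S_0$. This takes $O(|S|)$ equations, so we obtain an irreducible closed set $Y$ satisfying a bound of the same form. Let $Y_\Lambda$ be the closure of its image in $\Spec\Lambda/\varpi$. By Step 1, $Y_\Lambda$ has codimension at most $\frac14[F:\Q]+O(|S|)$, so it is not contained in $\Xi$. In particular $\rho$ is absolutely irreducible at the generic point of $Y$.

This improves the bound on $Y_\Lambda$. The ring $R\otimes_{P(\Gamma_\emptyset)}\TT$ is the completion, at a closed point, of a scheme of finite type over $\TT$, namely $\mathfrak X(\Gamma_\emptyset)_\TT$ with flags adjoined. Over absolutely irreducible points, its fibres have dimension $O(|S|)$ by Lemma \ref{smooth}. The dimension inequality for the closure of the image of $Y$ in this scheme gives $\dim Y_\Lambda\ge\dim Y-O(|S|)$.

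A non-trivial multiplicative relation among the $\chi_{v,i}$ on $I_v\cap\ker\epsilon$ defines a closed subset of $\Spec\Lambda/\varpi$ of codimension at least $d_v-1$. Since $d_v$ is large, this subset does not contain $Y_\Lambda$. A complete local domain of positive dimension has a one-dimensional prime outside any countable union of proper closed subsets \cite[Lemma 1.9]{Tho15}. Choose such a prime in $Y$ that avoids $\Xi$ and all these relations. It is good.

\emph{Step 4. Conclusion.} The point $r_0$ lies in $Z$ by (A3). Every component of $\TT$ dominates $\Lambda$, and $\TT\to R\otimes_{P(\Gamma_\emptyset)}\TT$ is flat at $r_0$ by Lemma \ref{smooth}. So $\dim Z\ge N[F:\Q]$. By Step 3 and Theorem \ref{RT}, $Z$ contains a component of $\Spec R$.

Suppose that it does not contain all of them. By Lemma \ref{conn} and Step 3, some good prime lies both on a component contained in $Z$ and on one that is not. This contradicts Theorem \ref{RT}. Hence $Z=\Spec R$, and (A3) applies to $r$.
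\end{proof}

\subsection{The Theorem of Moret-Bailly}

We use the theorem of Moret-Bailly in the following form \cite[Proposition 3.1.1]{BLGGT}. Let $Y/F$ be smooth and geometrically connected. Give non-empty open subsets of $Y(F_v)$ at finitely many places, including all the real ones. Then there is a base change $F'/F$, split at these places, and a point of $Y(F')$ lying in all the given subsets.

\begin{lem}\label{embed}
Let $K$ be $F$ or a CM extension of $F$. Let $H\to H'$ be a surjection of finite groups, and let $\phi:G_K\to H'$ be a homomorphism. Suppose that $\phi$ lifts to $H$ locally above a finite set of places of $F$ that includes the real ones. Then $\phi$ lifts to $H$ after a base change that is split at these places.
\end{lem}
\begin{proof}
Let $U$ be the open subset of the regular representation of $H$ on which $H$ acts freely. Twist $U/\ker(H\to H')$ by $\phi$. A point of this twist over a field gives a lift of $\phi$ over that field. Conversely a local lift gives local points, since every twist of $U$ is open in an affine space. Apply the theorem of Moret-Bailly to the restriction of scalars to $F$.
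\end{proof}

We recall the Dwork family from \cite[\S1]{HSBT}. For $N$ even, it gives lisse $\Z_l$-sheaves $V_l$ of rank $N$ on $\mathbb A^1\setminus\mu_{N+1}$, with perfect alternating pairings to $\Z_l(1-N)$. The fibres form compatible systems that are pure of weight $N-1$ and have Hodge--Tate weights $0,\dots,N-1$. For $p$ larger than a constant $C(N)$, the geometric monodromy group of $V_p/p$ is $\Sp_N(\F_p)$. If $v(t)<0$ and $v\nmid l(N+1)$, then inertia at $v$ acts on $V_{l,t}$ unipotently with a single Jordan block, and Frobenius has eigenvalues $\pm(1,q_v,\dots,q_v^{N-1})$.

\begin{prop}\label{seed}
Let $p>\max(C(N),N+1)$. Let $\bar\rho:G_F\to\GSp_N(\F_p)$ have multiplier $\bar\epsilon^{1-N}$, and give it a stable self-dual full flag at each $v\mid p$. After a base change, $\bar\rho$ has an ordinary lift to $\GSp_N(\Z_p)$ with multiplier $\epsilon^{1-N}$ whose flags reduce to the given ones. The lift is absolutely irreducible in characteristic zero, also after any finite extension. It comes from a cuspidal representation of weight zero that is an unramified twist of Steinberg above $p$.
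\end{prop}
\begin{proof}
Fix a prime $\ell\nmid p(N+1)$, and consider totally real $t$ with negative valuation at all places above $p\ell$. Each $V_{l,t}$ is absolutely irreducible, also after any finite extension. Indeed, the determinant of a subrepresentation of rank $j$ is pure of weight $j(N-1)$, while the local description at $p$ or $\ell$ gives it weight $j(j-1)$.

By \cite[Theorem 5.4.1]{BLGGT}, a regular, irreducible, totally odd polarized compatible system becomes automorphic after a base change. Here the cuspidal representation has weight zero. By local-global compatibility it is an unramified twist of Steinberg above $p$, so it is ordinary \cite[Lemma 5.6]{Ger}. Thus $V_{p,t}$ is potentially ordinary, with graded characters $1,\epsilon^{-1},\dots,\epsilon^{1-N}$.

Apply this first to $t_0=1/(p\ell)$. After a base change, $V_{p,t_0}$ is ordinary with these characters, and $\bar\rho$, $\bar\epsilon$ and $V_{p,t_0}/p$ are trivial at the places above $p\ell$. Let $Y/F$ be the curve classifying $t$ together with a symplectic isomorphism $V_{p,t}/p\cong\bar\rho$. It is geometrically connected. It has real points, because all involutions of multiplier $-1$ are conjugate under $\Sp_N(\F_p)$.

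At the places above $p\ell$ choose local points of $Y$ over $t_0$. Above $p$, choose the isomorphism so that it matches the two flags. The theorem of Moret-Bailly gives a point $t$ close to these local points. We take the lift to be $V_{p,t}$, over a further base change where it is automorphic.

It remains to check the flags, which we do before this last base change. For $v\mid p$, the potentially ordinary flag of $V_{p,t}$ is $G_v$-stable by uniqueness. Its characters are $\Z_p$-valued and residually trivial, so they are exactly $1,\dots,\epsilon^{1-N}$. The flag is therefore given by the eigenlines of a fixed $g\in G_v$ with $\epsilon(g)\neq1$. Its reduction depends only on the action of $g$ on $V_{p,t}/p^m$, for an $m$ depending only on $\epsilon(g)$ and $N$. This action is locally constant on $Y(F_v)$, so the reduction is the same as at $t_0$.
\end{proof}

\subsection{The Potential Automorphy Theorem}

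Let $K_0$ be an imaginary quadratic field in which $p$ splits. Its anticyclotomic $\Z_p$-extension gives an ordinary character
\[\kappa:G_{K_0}\to1+p\Z_p\]
with $\kappa^c=\kappa^{-1}$ and weights $\pm z$, where $z$ is a power of $p$. It is trivial on the decomposition groups at the primes that do not split in $K_0$.

Let $r$ be a polarized representation whose multiplier is $\epsilon^{-h}$ times a character of finite order. If a constituent of $\rho\otimes\overline\Q_p$ is pure of weight $w$, we call $w-h$ its \emph{normalized weight}.

\begin{thm}\label{potaut}
Let $r$ be admissible of rank $N/2$ for a CM field $K\supset K_0$, and let $p>\max(C(N),2N^2)$. After a base change, there are an ordinary character $\psi$ of $G_K$ and a CM extension $K'/F$ such that the semisimplification of
\[\big(\Ind_{G_K}^{G_F}\rho\otimes\psi\big)\big|_{G_{K'}}\]
comes from an automorphic representation of a definite unitary group of rank $N$.
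\end{thm}
\begin{proof}
The character $\bar\epsilon^{1-N}\bar\mu^{-1}$ is totally even. Apply Lemma \ref{embed} to the group of monomial matrices in $\GL_2(\F_p)$, mapped onto $\F_p^\times\times\{\pm1\}$ by the determinant and the sign. After a base change we obtain $\theta:G_K\to\F_p^\times$ with $\theta\circ\Ver=\bar\epsilon^{1-N}\bar\mu^{-1}$. Multiply $\theta$ by $\nu/\nu^c$, where $\nu$ has inertial image $\F_p^\times$ at a new split prime and is unramified at its conjugate. Then some $g_0\in G_K$ acts trivially on $\bar\rho$, $\bar\rho^c$ and $\mu_p$, and satisfies $\theta(g_0)\ne\theta^c(g_0)$.

Let $\psi$ be the product of the Teichm\"uller lift of $\theta$, the square root of the pro-$p$ part of $\epsilon^{1-N}\mu^{-1}$, and $\kappa^{m/2}$. For $m$ of the right parity, $\psi$ is ordinary. The representation $\rho'=\Ind(\rho\otimes\psi)$ is symplectic with multiplier $\epsilon^{1-N}$ \cite[\S1.1]{BLGGT}. For $m$ large, at each place above $p$ all the weights of one summand of $\rho'|_{G_K}$ are smaller than those of the other. So $\rho'$ is ordinary.

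Choose a CM extension $K'/F$, split above $p$ and linearly disjoint from all the fields in use. The symplectic form makes $\rho'|_{G_{K'}}$ into a polarized representation $r'$. We claim that $r'$ is admissible.

The element $g_0$ separates the two summands of $\bar\rho'|_{G_K}$. So every subrepresentation of $\bar\rho'$ is induced, and (a) and (b) for $r'$ follow from the same properties of $r$. The module $\fu'$ is the direct sum of its diagonal and off-diagonal parts with respect to the two summands, compatibly with the markings. The off-diagonal part is nonpositive by Lemma \ref{mirror}. The diagonal part is $\fu\oplus(\fu\otimes\eta_K\eta_{K'})$, where $\eta_K,\eta_{K'}$ are the quadratic characters of the two CM fields. It is nonpositive because $\eta_K\eta_{K'}$ is totally even and trivial above $p$.

Now apply Proposition \ref{seed} to $\bar\rho'$, and then Theorem \ref{lift} to $r'$.
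\end{proof}

\begin{cor}\label{string}
In the situation of Theorem \ref{potaut}, suppose that all the constituents of $\rho\otimes\overline\Q_p$ are pure. If $\omega\ge1$ is a normalized weight of $r$, then so is $\omega-2$.
\end{cor}
\begin{proof}
The representations $r$ and $r'$ have the same set of normalized weights. Choose a place $v$ that splits in $K'$ and at which everything is unramified. The local component at $v$ of the automorphic representation is a unitary spherical representation of $\GL_N(F_v)$. Its Satake parameters have absolute values $q_v^{\omega/2}$, where $\omega$ runs over the normalized weights.

By Tadi\'c's classification \cite{Tad}, this representation is induced from characters $\xi_i\circ\det$ of groups $\GL_{n_i}$, where $|\xi_i|=|\cdot|^{s_i}$ and $|s_i|<1/2$. So the normalized weights form a union of progressions with difference $2$, and the smallest member of each progression is less than $1$.
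\end{proof}

\section{Tensor Products of Regular Representations}

In this chapter we prove Theorem \ref{tensor}. Write $d=2e+1$, and put
\[s=(a+b+2)^2+e+1,\qquad t=2s-1+e.\]
The ranks of $A$ and $B$ are at most $a+1$ and $b+1$. So all the ranks below are bounded in terms of $a$ and $b$, and we take $p_0(a,b)$ large compared with them.

Suppose that the theorem is false. By hypothesis (2), the groups $H^1(G_{K,S},\Hom(A,B'))$ and $H^1(G_w,\Hom(A,B'))$ for $w\mid p$ are torsion-free. The kernel of localization is therefore saturated, and it contains a class with non-zero reduction. We obtain an extension
\[0\longrightarrow B'\longrightarrow\EE\longrightarrow A\longrightarrow0\]
that is non-split modulo $p$ and split at every place above $p$.

\subsection{The Blocks}

Adjoin to $K$ an imaginary quadratic field $K_0$ that is linearly disjoint from the fields in use, in which $p$ splits and the prime below $\q$ does not. This replaces $\Frob_\q$ by at most its square. Let $F$ be the maximal totally real subfield of $K$, and let $\Sigma$ be the set of places above $p$ at which $\kappa$ has positive weight.

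After a base change, there are primes $\q_1,\dots,\q_{t-1}$ above $\q$, with the same completion as $\q$, that lie over distinct primes of $F$ split in $K$.

The Grunwald--Wang theorem lets us change the prime-to-$p$ parts of $\chi_A$ and $\chi_B$ so that they take values in $\mu_{p-1}$, without changing $\alpha$ and $\beta$. Some $p$-power of each pro-$p$ part takes values in $1+p\Z_p$, because the inertia groups above $p$ generate an open subgroup of the maximal abelian pro-$p$ quotient of $G_{K,S}$. The fields $\Q_p(\mu_{p^j},(1+p)^{1/p^j})$ are totally ramified. So both characters take values in a ring $\OO$ with residue field $\F_p$, and we extend scalars to it.

We define blocks $X_1,\dots,X_t$. The blocks $X_1,X_3,\dots,X_{2s-1}$ are twists of $\EE$, and all the others are characters. For $X=\EE\otimes\psi$ put $\mathrm{top}(X)=\chi_A\psi$ and $\mathrm{bot}(X)=\chi_B\psi$. For a character $X$ put $\mathrm{top}(X)=\mathrm{bot}(X)=X$. The blocks are determined by
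\begin{equation}\label{blocks}
X_1=\EE\otimes\lambda_1,\qquad\mathrm{bot}(X_{j+1})=\mathrm{top}(X_j)\,\epsilon^{-1}\lambda_{j+1}.
\end{equation}
Here $\lambda_j=\kappa^{m_j}\nu_j$, where the $m_j$ are large integers and the characters $\nu_j:G_K\to\mu_{p-1}$ are chosen as follows. Fix new primes $\fr_1,\dots,\fr_t$ of norm $1$ modulo $p-1$, lying over distinct primes of $F$ split in $K$. By the Grunwald--Wang theorem we can require:
\begin{enumerate}
\item[(i)] $\nu_j$ maps the inertia group at $\fr_j$ onto $\mu_{p-1}$. It is unramified at the other $\fr_i$, and at all the $\fr_i^c$, $\q_i$ and $\q_i^c$.
\item[(ii)] $\nu_{j+1}(\Frob_{\q_j})=1$.
\item[(iii)] The value $\mathrm{top}(X_j)(\Frob_{\q_j})$ is not congruent to an eigenvalue of $\Frob_{\q_j}$ on $X_i$ for $i<j$. We achieve this by the choice of $\nu_j(\Frob_{\q_j})$.
\end{enumerate}
Enlarge $S$ to contain all the ramified places, but not the $\q_j$ or their conjugates.

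By (i), the image of $G_K$ acting on $\mu_p$ and on all the $\bar X_j$ and $\bar X_j^c$ contains a central subgroup $\mathcal T$. Its elements act trivially on $\mu_p$, and by arbitrary scalars $z_j,z_j'\in\F_p^\times$ on $\bar X_j,\bar X_j^c$. Let $\mathcal T_0$ be the subgroup on which $z'_j=z_j^{-1}$ for all $j$.

Put $\mu=(X_t\circ\Ver)\epsilon^{-1}$, a totally odd character of $G_F$. For a $G_K$-module $X$ put $X^*=X^{c,\vee}\otimes\mu$. Then $X_t^*=X_t\epsilon^{-1}$, so $X_t$ has normalized weight $\omega(X_t)=-1$. Write $B_i\subset X_{2i-1}$ and $A_i=X_{2i-1}/B_i$ for the twists of $B'$ and $A$.

\begin{lem}\label{weights}
The blocks have the following properties.
\begin{enumerate}
\item[(1)] At each place above $p$, the Hodge--Tate weights of $\bigoplus_j(X_j\oplus X_j^*)$ are distinct.
\item[(2)] At $w\in\Sigma$, the weights of $X_j\oplus X_j^*$ exceed those of $X_i\oplus X_i^*$ for $i<j$. At the other places above $p$ the order is reversed.
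\item[(3)] The weights of $B_i$ exceed those of $A_i$. For $j<2s-1$, the weights of $X_j$ exceed those of $X_j^*$.
\item[(4)] The largest normalized weight is $\omega(B_1)\geq1$, and $\omega(B_1)-2$ is not a normalized weight.
\end{enumerate}
\end{lem}
\begin{proof}
Put $w_0=2n-2-a-b\ge 2d+a+b+2$. From \eqref{blocks}, the last $e$ blocks have normalized weights $2-d,4-d,\dots,-1$, and
\[\omega(A_s)=-d,\quad\omega(B_i)=\omega(A_i)+w_0,\quad\omega(X_{2i})=\omega(B_{i+1})-2,\quad\omega(A_i)=\omega(B_{i+1})-4,\]
the last two formulas holding for $i<s$. For such $i$ we get $\omega(A_i)\ge w_0-d-4\ge a+1$.

At a given place, the Hodge--Tate weights of $A_i$, of $B_i$ and of a character lie in intervals of lengths $a$, $b$ and $0$. For any such constituent $Y$, the interval of $Y^*$ is that of $Y$ shifted by $-\omega(Y)$. This gives (3).

Up to a common shift, the intervals of $A_s$, $A_s^*$ and $B_s$ are
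\[[0,a],\qquad[d,d+a],\qquad[n-1-b,n-1],\]
and that of $B_s^*$ consists of negative integers. They are disjoint because $d>a$ and $n\ge a+b+d+2$. Taking the $m_j$ large now gives (1) and (2). Finally, every normalized weight other than $\omega(B_1)$ is at most $\omega(B_2)=\omega(B_1)-(w_0-4)$, and $w_0\ge8$.
\end{proof}

\subsection{Construction of the Extension}

Let $M$ be a finite free $\OO$-module with an action of $G_{F,S}$ and with $G_v$-stable direct summands $M_v^+$ for $v\mid p$. Put
\[C_S(M)=\mathrm{Cone}\Big(C^\bullet(G_{F,S},M)\to\bigoplus_{v\mid p}C^\bullet(G_v,M/M_v^+)\Big)[-1].\]
The Euler characteristic formulas give
\begin{equation}\label{euler}
\dim H^2(C_S(\bar M))\le\dim\Sel(F,\bar M)-\chi(\bar M)[F:\Q]+O(|S|\dim\bar M).
\end{equation}

\begin{lem}\label{residues}
Let $Q$ be a set of more than $\dim H^2(C_S(\bar M))$ primes outside $S$, and let $m_q\in M(-1)^{G_q}$ for $q\in Q$. There is a class in $H^1(G_{F,S\cup Q},M)$ that comes from $M_v^+$ at each $v\mid p$ and has residues $c_qm_q$ at $Q$, with some $c_q\in\OO^\times$.
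\end{lem}
\begin{proof}
There is an exact sequence
\[H^1(C_{S\cup Q}(M))\to\bigoplus_{q\in Q}M(-1)^{G_q}\to H^2(C_S(M)).\]
The last module is generated by fewer than $|Q|$ elements. So the kernel of the map $\OO^Q\to H^2(C_S(M))$ defined by the $m_q$ is not contained in $\varpi\OO^Q$.
\end{proof}

We now construct, after successive base changes, extensions
\[0\longrightarrow D_j\longrightarrow D_{j+1}\longrightarrow X_{j+1}\longrightarrow0,\qquad D_1=X_1.\]
They will be split at the places above $p$ outside $\Sigma$, and each $\bar D_j$ will have a unique composition series. While constructing $D_j$ we keep the primes of $F$ below $\q_j,\dots,\q_{t-1}$ totally split and outside $S$.

Suppose that $D_j$ is given. Let $M$ be the induction to $G_F$ of $\Hom(X_{j+1},D_j)$. Mark it so that there is no condition at $\Sigma$ and the class is trivial at the other places above $p$. Then $\chi(\bar M)=0$, and $\bar M$ is nonpositive by Lemma \ref{mirror}. Let $Q$ be the set of primes of $F$ that come from $\q_j$. The ratio $|Q|/[F:\Q]$ is unchanged by a base change split at $Q$. So by Theorem \ref{small} and \eqref{euler} we may assume that $|Q|>\dim H^2(C_S(\bar M))$.

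By (iii) and hypothesis (3), $D_j$ contains an eigenvector of $\Frob_{\q_j}$ with eigenvalue $\mathrm{top}(X_j)(\Frob_{\q_j})$ whose image in the irreducible quotient of $\bar D_j$ is non-zero. Likewise $X_{j+1}$ has a linear form with eigenvalue $\mathrm{bot}(X_{j+1})(\Frob_{\q_j})$ that is non-zero on the socle of $\bar X_{j+1}$. We have $\lambda_{j+1}(\Frob_{\q_j})=1$, so by \eqref{blocks} their tensor product is an invariant of $\Hom(X_{j+1},D_j)(-1)$.

Apply Lemma \ref{residues} to these invariants, and let $D_{j+1}$ be the resulting extension. The new subquotient of length two of $\bar D_{j+1}$ is ramified at a prime above $\q_j$, while its constituents are not. So it is non-split. We add $Q$ to $S$ and continue.

Finally put $D=D_t$. Let $r_1$ be the polarized representation $D\oplus D^*$ with multiplier $\mu$, and let $\fn=\Hom(D^*,D)\subset\ad r_1$. By Lemma \ref{weights}, $r_1$ is ordinary. Mark $\fn$ by its intersections with the stabilizers of the ordinary flags.

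The module $\fn$ has the quotient $\Hom(X_t^*,X_t)=\OO(1)$. Let $\fn_0$ be the kernel. Choose $z\in\F_p^\times$ with $z^2\ne1$, and take the element of $\mathcal T$ with $z_j=z_j'=z$ for $j<t$ and $z_t=z_t'=1$. Its eigenvalues on the constituents of $\bar\fn_0(-1)$ are $z$ and $z^2$. So at every prime $q$ with this Frobenius, $\fn(-1)$ has an invariant that maps to a generator of $\OO$.

Apply Lemma \ref{residues} to sufficiently many such primes. We obtain a cocycle $y$ with values in $\fn$ whose image in $H^1(G_K,\F_p(1))$ is non-zero. Put $r=(1+y)r_1$. This is a polarized representation with successive graded pieces
\[X_1,\dots,X_t,X_t^*,\dots,X_1^*.\]
The local conditions we imposed show that $r$ is ordinary. They also show, by induction, that at each place above $p$ there is an $\OO$-basis adapted both to the ordinary flag and to the filtration by the constituents. In particular, the relative position of these two filtrations modulo $\varpi$ is the one given by the Hodge--Tate weights.

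\subsection{Proof of Theorem \ref{tensor}}

By Lemma \ref{weights}(4), the next proposition contradicts Corollary \ref{string}. It therefore proves the theorem.

\begin{prop}
The representation $r$ is admissible.
\end{prop}
\begin{proof}
All the subquotients of length two are non-split, by construction and by duality. The group $\mathcal T$ acts on the $2t$ blocks by distinct characters, except that $X_t$ and $X_t^*$ share a character. These two differ by $\epsilon$, and $\bar A\not\cong\bar B'$ by hypothesis (2). This proves (a). A twist by a power of $\bar\epsilon$ that preserves $\bar\rho^{ss}$ must preserve $\bar X_t\oplus\bar X_t\bar\epsilon^{-1}$. Such a twist is trivial, because $\bar\epsilon^2\ne1$. This proves (b).

For (c), filter $\fu$ by the distance between blocks. For a submodule $M\subset\fu$ we have $\chi(M)\le\chi(\gr M)$. Decompose $\gr M$ under $\mathcal T_0$, which acts on both $\bar X_j$ and $\bar X_j^*$ by $z_j$. The characters that occur are the $z_i/z_j$. By Lemma \ref{weights}(2) and Lemma \ref{mirror}, the sum of the eigenspaces with $i\ne j$ has $\chi\le0$.

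The invariants of $\mathcal T_0$ in degree zero lie in the spaces $\Hom(\bar A_i,\bar B_i)$ and their conjugates. These have zero marking by Lemma \ref{weights}(3). The remaining invariants in $\gr\fu$ are the modules
\[Y_j=\Hom(\bar X_j^*,\bar X_j),\]
which lie in distinct degrees. For $j<2s-1$ the marking of $Y_j$ is zero, again by Lemma \ref{weights}(3). So $\chi(M)\le0$ unless $\gr M$ meets $Y_j$ non-trivially for some $j\ge2s-1$.

We claim that if $\gr M\cap Y_{j+1}\ne0$, then $Y_j\subset\gr M$. Let $H\subset G_K$ be the subgroup that acts trivially on all the residual blocks and on $\mu_p$. The degree one part of $\bar\rho(g)-1$ is a homomorphism $H\to\gr^1\fu$. Its image $\mathcal I$ is a $G_K$-submodule, and $[\mathcal I,\gr M]\subset\gr M$.

Under $\mathcal T_0$, the component of $\mathcal I$ in $\Hom(\bar X_{j+1},\bar X_j)$ is a direct summand of $\mathcal I$. One of the two blocks is a character, so $\Hom(\bar X_{j+1},\bar X_j)$ has a unique irreducible quotient. The extension class in this quotient is non-zero. It stays non-zero on $H$, because the central subgroup $\mathcal T_0$ acts on the quotient by a non-trivial character. Therefore $\mathcal I$ contains all of $\Hom(\bar X_{j+1},\bar X_j)$. In the same way it contains $\Hom(\bar X_j^*,\bar X_{j+1}^*)$. For $x,x'$ in these two spaces and $0\ne m\in Y_{j+1}$, we have $[x,[x',m]]=-xmx'$. These elements span $Y_j$, which proves the claim.

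In the remaining case, then, $\gr M$ contains $Y_1,Y_3,\dots,Y_{2s-3}$. The invariants of a complex conjugation on each of these modules have dimension $\binom{\operatorname{rank}\EE}2\ge1$. So together they contribute at most $-(s-1)$ to $\chi(\gr M)$. The modules $Y_j$ with $j\ge2s-1$ contribute at most their total dimension, which is at most $(a+b+2)^2+e=s-1$. Hence $\chi(M)\le0$.
\end{proof}

\section{K3 Surfaces with Large Picard Rank}

\subsection{Frobenius Eigenvalues as Values of Hecke Characters}

Hypothesis (3) of Theorem \ref{tensor} is verified with the following construction, which is due in substance to Honda \cite{Hon}.

\begin{lem}\label{honda}
Let $\q\nmid2p$ be a prime of $K$ with $K_\q=\Q_q$. Let $M\subset\Q_p$ be a CM field that is Galois over $\Q$. Let $\alpha\in M$ be a unit away from $q$ with $\alpha\alpha^c=q^w$. Let $\q'\mid\q$ be a prime of $KM$ of residue degree $f$. Then $\alpha^f$ is the value at $\Frob_{\q'}$ of an ordinary character of $G_{KM}$ that is unramified above $q$.
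\end{lem}
\begin{proof}
Let $\mathfrak Q$ be the prime of $M$ below $\q'$, with decomposition group $\mathcal D\subset\Gal(M/\Q)$. Since $\alpha\alpha^c=q^w$, there are integers $n_\sigma$ such that
\[n_\sigma+n_{c\sigma}=w,\qquad\sum_{\sigma\in\tau\mathcal D}n_\sigma=f\operatorname{ord}_{\tau\mathfrak Q}(\alpha)\quad\text{for all }\tau .\]
Take an algebraic Hecke character of $M$ with this infinity type and with conductor prime to $q$. Its value at $\mathfrak Q$, divided by $\alpha^f$, is an algebraic unit all of whose absolute values are $1$. So it is a root of unity, and we remove it by a twist of finite order. Now compose with the norm from $KM$, noting that $\q'$ has degree one over $\mathfrak Q$. The associated $p$-adic character is ordinary because $p$ splits completely in $M$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Soul\'e's theorem deals with the N\'eron--Severi part. For the transcendental part, it is enough to show that $H^1(G_{K,S},T_p(3-n))$ injects into the local cohomology above $p$, as explained after Theorem \ref{tensor}. For this we may enlarge $K$ and $S$. So we assume that $K$ is CM and acts on $T_p(1)$ with determinant one. We take $p$ unramified in $K$ and prime to the discriminant of $T$.

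The lattice $T\otimes\Z_p$ is split, so we have a representation $G_K\to\SO_4(\Z_p)$ into the split orthogonal group. The Hodge group of $T$ is $\SO(T)$ by \cite{Zar}. By \cite{CM}, the image of $G_K$ has index bounded independently of $p$. For $p$ large, the residual image therefore contains the image of $\SL_2(\F_p)\times\SL_2(\F_p)$.

At $w\mid p$, ordinary reduction gives a $G_w$-stable filtration of $T_p(1)$ with graded pieces of ranks $1,2,1$, on which inertia acts by $\epsilon,1,\epsilon^{-1}$ \cite{BK86}. The first step is an isotropic line, so $G_w$ maps into a Borel subgroup.

Consider the central extension
\[\mathrm{GSpin}_4=\{(g,h)\in\GL_2\times\GL_2:\det g=\det h\}\longrightarrow\SO_4 .\]
It splits over a Borel subgroup. By Lemma \ref{embed}, the residual representation lifts to $\mathrm{GSpin}_4(\F_p)$ after a base change split above $p$. The pro-$p$ part of the kernel $\Z_p^\times$ splits off by means of the determinant. So the $p$-adic representation lifts too, and we can prescribe the pro-$p$ part of its determinant.

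We obtain $\Z_p$-representations $A$ and $C$ of rank two such that
\[T_p(1)=\Hom(A,C)\otimes\Q_p,\qquad\det A=\det C=\epsilon^{-1}\phi,\]
where $\phi$ takes values in $\mu_{p-1}$. The local filtration shows that $A$ and $C$ are ordinary with weights $0,1$. Both are pure of weight one, because the square of a Frobenius eigenvalue at $v$ is $q_v\phi(\Frob_v)$ times a product of two eigenvalues on $T_p(1)$.

We apply Theorem \ref{tensor} with $a=b=1$ and $B=C^\vee(-1)$. Then $d=3$, $B'=C(2-n)$ and $V=T_p(3-n)$. The image of the kernel of $\bar\epsilon$ on $\bar A\oplus\bar C$ contains $\SL_2(\F_p)\times\SL_2(\F_p)$, which gives (1). Inertia above $p$ acts on the constituents of $\Hom(\bar A,\bar B')$ by $\bar\epsilon^{\,i-n}$ with $i=1,2,3$. These characters are non-trivial, which gives (2).

For (3), let $z$ generate $\F_p^\times$. Choose $\q\notin S$ with $K_\q=\Q_q$ and $q\equiv1\pmod p$, whose Frobenius has eigenvalues $z^{\pm1}$ on $\bar A$ and $z^{\pm2}$ on $\bar C$. Then $\phi(\Frob_\q)=1$, and the eigenvalues $\alpha,q/\alpha$ on $A$ and $\gamma,q/\gamma$ on $C$ lie in $\Z_p$.

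The characteristic polynomial of $\Frob_\q$ on $(\wedge^2T_p)(1)$ is rational, and its roots are
\[\alpha^2,\quad q^2/\alpha^2,\quad\gamma^2,\quad q^2/\gamma^2,\quad q,\quad q.\]
So $\alpha$ and $\gamma$ are Weil numbers of weight one and are units away from $q$. They generate a Galois CM field $M\subset\Q_p$ of degree at most $64$.

Pass to $KM$. This extension is split above $p$ and has degree at most $64$, so for large $p$ it preserves (1), (2) and the equality $[K(\zeta_p):K]=p-1$. Lemma \ref{honda}, applied to $\alpha$ and $q^{n-2}\gamma$, gives the characters $\chi_A$ and $\chi_B$. The residue degree $f$ is at most $64$, so $z^{2f}\ne z^{\pm4f}$ for large $p$. Thus (3) holds. None of the lower bounds on $p$ depends on $n$. \qed

\begin{cor}\label{BKcor}
In the situation of Theorem \ref{main}, we have $H^1_f(K,T_p(3-n))=0$ and
\[\dim H^1_f(K,T_p(n))=4[K:\Q]-\sum_{v\mid\infty}\dim T_p(n)^{G_v},\]
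as predicted by Bloch and Kato. Moreover, for every integer $j\not\equiv1,2,3\pmod{p-1}$, the weak Leopoldt conjecture holds for $T_p(j)$ over the cyclotomic $\Z_p$-extension of $K$.
\end{cor}
\begin{proof}
The first assertion follows from the injectivity just proved. At every $v\in S$, the groups $H^0(G_v,T_p(n))$ and $H^2(G_v,T_p(n))$ vanish. The Hodge--Tate weights of $T_p(n)$ are negative, so $H^1_f(K,T_p(n))=H^1(G_{K,S},T_p(n))$. The formula is now the global Euler characteristic formula.

For the last assertion choose $n\ge7$ with $n\equiv j\pmod{p-1}$. The second Iwasawa cohomology group of a lattice in $T_p(n)$ has finite coinvariants, so it is torsion. The same then holds for its twist $T_p(j)$.
\end{proof}

\subsection{Products of Elliptic Curves}

For the Kummer surface of $E_1\times E_2$, the same argument applies to the higher tensor constructions. Their Hodge numbers are unbounded.

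\begin{thm}
Let $E_1,E_2$ be elliptic curves over a totally real or CM field $K$, without complex multiplication and not isogenous over $\overline K$. Let $a,b\ge1$, and let $d$ be the least odd integer greater than $a$. Let $p$ be a sufficiently large prime above which both curves have good ordinary reduction. Then
\[H^2\big(G_{K,S},\Sym^aH^1(E_1)\otimes\Sym^bH^1(E_2)\otimes\Q_p(n)\big)=0\]
for every $n\ge a+b+d+2$ with $n\not\equiv1,\dots,a+b+1\pmod{p-1}$.
\end{thm}
\begin{proof}
We may assume that $K$ is CM. Take $A=\Sym^aH^1(E_1,\Z_p)$ and $B=\Sym^bH^1(E_2,\Z_p)$. By \cite{Ser}, the joint residual image of the two curves contains $\SL_2(\F_p)\times\SL_2(\F_p)$ for large $p$. This gives (1), and the congruence condition on $n$ gives (2).

For (3), choose $\q$ as in the previous proof, now with residual eigenvalues $z^{\pm1}$ on $H^1(E_1)$ and $z^{\pm(a+1)}$ on $H^1(E_2)$. The Frobenius eigenvalues generate a Galois CM field $M\subset\Q_p$ of degree at most $4$. Apply Lemma \ref{honda} to the eigenvalues on $A$ and $B'$ that reduce to $z^a$ and $z^{(a+1)b}$. For large $p$, their $2f$-th powers are not residual eigenvalues of $\Frob_\q^{2f}$ on the other factor. So Theorem \ref{tensor} applies over $KM$.
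\end{proof}

\end{document}
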